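# The sextic theta function on GL(5), and a new zero-free half-plane for the Riemann zeta function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Theta$ be the supremum of the real parts of the zeroes of $\zeta$. The Riemann hypothesis asserts that $\Theta=1/2$, or equivalently that the de Bruijn–Newman constant vanishes. OpenAI recently obtained $\Theta\le7/8$, and refinements of that argument reach $0.87488\ldots$. We prove $\Theta\le 13/15=0.8666\ldots$, and the same bound for every Hecke $L$-function of every number field. The proof realises the Möbius function as a Whittaker coefficient of the theta function on the six-fold cover of $GL(5)$. It uses no earlier zero-free half-plane and no numerical computation.

## 1. Introduction

Put $H_0(z)=\frac18\xi(\frac12+\frac{iz}2)$, and let $H_t$ be its evolution under $\partial_tH_t=-\partial_{zz}H_t$. The de Bruijn–Newman constant $\Lambda$ is the first time at which all zeroes of $H_t$ are real. Let $\Theta$ be the supremum of the real parts of the zeroes of $\zeta$. Both numbers measure the possible failure of the Riemann hypothesis: $2\Theta-1$ is how far the zeroes of $H_0$ can lie from the real axis, and $\Lambda$ is how long they take to reach it.

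Rodgers and Tao [RT] proved $\Lambda\ge0$. Polymath [Po] proved $\Lambda\le0.22$, Platt and Trudgian [PT] lowered this to $0.2$, and further computer-assisted bounds have followed [PR]. As [Po, §10] explains, such computations gain only logarithmically in the height reached, and doing better appears to require a far larger zero-free region.

Until 2026 nothing beyond $\Theta\le1$ was known. OpenAI then obtained $\Theta\le7/8$ [O1], with a separate proof of $11/12$ [O2]. The value $7/8$ was refined to $0.874958$ by Liu [L1] and to $0.8748867$ by Xu and Sang [XS], and the method was carried to other number fields in [L2]. (The title of the preprint [L3] announces the generalised Riemann hypothesis. We have not checked it and do not treat it as established.) Our main result is the following.

**Theorem 1.1 (New zero-free half-plane).** *Let $\omega$ be a unitary Hecke character of a number field. Then $L(s,\omega)\neq0$ for $\operatorname{Re}s>13/15$. In particular $\Theta\le13/15$.*

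The explicit formula and de Bruijn's theorem [dB, Theorem 13] then give:

**Corollary 1.2.** *One has $\sum_{n\le x}\Lambda(n)=x+O(x^{13/15}\log^2x)$, where $\Lambda(n)$ is the von Mangoldt function. For $t\ge0$, every zero $x+iy$ of $H_t$ obeys $y^2\le\max(\frac{121}{225}-2t,0)$.*

The proof combines an identity with an estimate. We state both now, leaving precise definitions to Section 2. We work with the $S$-integers $\mathfrak o$ of a field containing the twelfth roots of unity. Let $H(\mathbf C;\mathbf m)$ be the coefficients of the sextic Weyl group multiple Dirichlet series of type $A_4$, let $\eta$ be a certain Jacobi sum Hecke character, and define $\tau$ on ideals of $\mathfrak o$ by
$$\sum_n\frac{\tau(n)}{|n|^s}=\prod_p\frac{1-\bar\eta(p)|p|^{-s}}{1-|p|^{3-6s}}.\tag{1.1}$$
Thus $\tau=\mu\bar\eta$ away from multiples of sixth powers. Put $\varpi=\frac15(3,6,4,2)$. In Section 3 we prove:

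**Theorem 1.3 (A formula for the Möbius function).** *For non-zero $n\in\mathfrak o$,*
$$\tau(n)=\sum_{\mathbf C}H(\mathbf C;1,n,1,1)\,W(\mathbf C,n),$$
*where $\mathbf C=(C_1,\dots,C_4)$ runs modulo sixth powers of units. The weight $W$ is a fixed finite sum of class functions times smooth functions of $t_i=\log(|C_i|/|n|^{\varpi_i})$. These smooth functions and all their derivatives are $O(e^{-\mathbf v\cdot\mathbf t})$ for each fixed $\mathbf v\in(-\frac16,\infty)^4$.*

In Sections 4–6 we prove:

**Theorem 1.4 (Main estimate).** *Let $D\geq 1$, and let $V(n,\mathbf C)$ be a cutoff of sizes $D$ and $D^{\varpi_i}e^{t_i}$ which oscillates in $n$ and is radial in each $C_i$. Then*
$$\sum_{n,\mathbf C}|n|^{-1/2}H(\mathbf C;1,n,1,1)V(n,\mathbf C)\lessapprox D^{11/30}\max_{\mathbf v\in[-1/12,\,1]^4}e^{\mathbf v\cdot\mathbf t}.$$

Informally, take $\mathbf t=0$. Poisson summation in $n$, $C_2$ and $C_1$ turns the sum into $\sum_a|a|^{-1/2}\mathcal W(a)\mathcal B(a)$, where $a$ has the much smaller size $M=D^{3/5}$. The factor $\mathcal W$ is a metaplectic $GL(3)$ coefficient and is bounded in mean square. The factor $\mathcal B$ is a sum of cubic Gauss sums against sextic $GL(2)$ coefficients, of length $N=D^{4/5}$. We show that $\sum_a|\mathcal B(a)|^2\lessapprox M^{1/3}N^{2/3}=D^{11/15}$. Cauchy–Schwarz then gives $D^{11/30}$, and $\frac12+\frac{11}{30}=\frac{13}{15}$.

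**Remark 1.5 (Sources of the ideas).** Three ideas come from [O2]: expressing $\mu$ through Gauss sums, arranging that a summation formula turns a twist into a quadratic one, and amplifying by perfect powers. The last has roots in [HB]. That the theta function on the $n$-fold cover of $GL(n-1)$ has explicit coefficients is due to Kazhdan and Patterson [KP]. Rank one residues were expressed as short sums, for numerical purposes, in [EP]. The sequence of Poisson summations was suggested by Weyl groupoids [He] and their use for multiple Dirichlet series in [SW]. The new points are the use of $GL(5)$ at the index $(1,n,1,1)$ and the factorisation above.

## 2. Notation

### 2.1. Gauss sums

In Sections 2–6, $F$ is a number field containing the twelfth roots of unity and $\varepsilon>0$ is small and fixed. The finite set of places $S$ is large in terms of $F$ and $\varepsilon$. It contains the infinite places, the ramified places and all places of small norm, and the ring $\mathfrak o$ of $S$-integers is principal. Put $F_S=\prod_{v\in S}F_v$ and $|x|=\prod_{v\in S}|x|_v$. Let $\psi=\prod\psi_v$ be the standard additive character.

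A *class function* depends only on the images of its arguments in the finite group $F_S^\times/F_S^{\times6}$. We write $\doteq$ for equality up to a class function of modulus one.

Fix a generator $p$ of each prime of $\mathfrak o$, in $F_S^{\times6}$ when possible, and put $q=|p|$, $u=q^{-1/2}$. Let $\chi_p(x)$ be the sextic residue symbol of $xp^{-v_p(x)}$ modulo $p$, so that $\chi_p(-1)=1$. Put $(x/c)=\prod_p\chi_p(x)^{v_p(c)}$ for coprime $x,c$, and $(x/c)=0$ otherwise. Hilbert reciprocity says
$$\prod_p\chi_p(x)^{v_p(y)}\doteq\prod_p\chi_p(y)^{v_p(x)},\tag{2.1}$$
with equality if $x,y$ lie in the same class or one of them lies in the trivial class. A *sextic character modulo* a squarefree $r$ is a product of powers of the $\chi_p$ with $p\mid r$, set equal to zero on elements not coprime to $r$.

Let $\gamma_t=u\sum^\times_{x\bmod p}\chi_p(x)^t\psi_p(x/p)$. Then $\gamma_0=-u$, and $\gamma_t\gamma_{-t}=1$ if $6\nmid t$. For $i\ge1$ put
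$$G_t(\ell,i)=q^{-i}\sum^\times_{x\bmod p^i}\chi_p(x)^t\psi_p(p^{\ell-i}x)=\begin{cases}0&\ell<i-1,\\ u\gamma_t&\ell=i-1,\\(1-u^2)1_{6\mid t}&\ell\ge i,\end{cases}$$
and put $G_t(\ell,0)=1_{\ell\ge0}$. Given integers $\mathbf t=(t_p)_{p\mid c}$, define
$$g_{\mathbf t}(m,c)=\prod_{p\mid c}G_{t_p}(v_p(m),v_p(c))\,\chi_p(c/m)^{t_p}.$$
When $t_p=t\,v_p(c)$ we write $g_t(m,c)$. This is the usual Gauss sum of $(\cdot/c)^t$, divided by $|c|$.

With $J$ the Jacobi sum, put $\eta(p)=-uJ(\chi_p,\chi_p^2)=-\gamma_1\gamma_2/\gamma_3$. By [W1] and the Hasse–Davenport relation, $\eta$ is a Hecke character, of infinity type $(z/|z|)^{\pm1}$ at each infinite place.

### 2.2. Cutoffs

A *cutoff of sizes* $|x_1|,\dots,|x_r|$ is a function $V_0(c_1/x_1,\dots,c_r/x_r)$, where $V_0$ lies in a bounded subset of $C_c^\infty((F_S^\times)^r)$. We fix one complex place, and require cutoffs to transform by a character under rotation of each variable at that place. The cutoff is *radial* in a variable if this character is trivial, and *oscillates* otherwise. Class functions may be absorbed into cutoffs.

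By Fourier series, a cutoff is a rapidly convergent combination of products of one-variable cutoffs, taken from a list that depends only on a box containing its support. We call this *separating variables*.

A sum over $|a|\le M$ is over generators of non-zero ideals, and $\sum^*$ restricts to squarefree ones. The notation $X\lessapprox Y$ means $|X|\ll\mathcal P^{O(\varepsilon)}Y$. Here $\mathcal P\ge2$ bounds all size parameters present and their reciprocals, and the constant in the exponent is absolute.

### 2.3. Twisted products

Let $Q(\mathbf k)=\sum_{i\le j}Q_{ij}k_ik_j$ be an integral quadratic form, with polar form $B$. For $\mathbf c\in(F^\times)^r$ put
$$\langle\mathbf c\rangle=\prod_p\prod_{i\le j}\chi_p(c_i)^{Q_{ij}v_p(c_j)}.$$
By (2.1), this is independent of the basis of $\mathbb Z^r$ up to $\doteq$, and
$$\langle\mathbf c\mathbf c'\rangle\doteq\langle\mathbf c\rangle\langle\mathbf c'\rangle\prod_p\prod_{i,j}\chi_p(c_i)^{B_{ij}v_p(c_j')}.\tag{2.2}$$
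Given local factors $f_p=\sum_{\mathbf k}f_p(\mathbf k)X^{\mathbf k}$, put
$$\Sigma(f,V)=\sum_{\mathbf c}V(\mathbf c)\langle\mathbf c\rangle\prod_pf_p(v_p(\mathbf c)).$$
Our local factors are power series in suitable coordinates, so these sums are finite.

### 2.4. The coefficients $H$

Let $l_1,\dots,l_r\ge0$. A *pattern* is an integer array $(a_{ij})_{0\le i\le j\le r}$ with strictly decreasing rows, with $a_{i-1,j-1}\ge a_{ij}\ge a_{i-1,j}$, and with top row given by $a_{0r}=0$, $a_{0,i-1}-a_{0i}=l_i+1$. Put
$$s_{ij}=\sum_{h\ge j}(a_{ih}-a_{i-1,h}),\qquad k_i=\sum_{j\ge i}(a_{ij}-a_{0j}),$$
$$H_p(\mathbf l)=\sum_{\text{patterns}}X^{\mathbf k}\prod_{1\le i\le j\le r}G_{s_{ij}}(a_{i-1,j-1}-a_{i-1,j}-1,\ a_{ij}-a_{i-1,j}).$$
Take $Q=\sum k_i^2-\sum k_ik_{i+1}$, and call the basis vectors $\alpha_i$. Define
$$H(\mathbf C;\mathbf m)=\langle\mathbf C\rangle\prod_p\Big([X^{v_p(\mathbf C)}]H_p(v_p(\mathbf m))\prod_i\chi_p(m_i)^{-v_p(C_i)}\Big).$$
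These are the coefficients of [BBFH, BBF], divided by $|C_1\cdots C_r|$. In rank one, $H(d;m)=g_1(m,d)$ and $H_p(\ell)=\sum_iG_i(\ell,i)X^i=P_\ell(X)$, where for every $\ell\in\mathbb Z$ we set
$$P_\ell(X)=\frac{1-u^2X^6-(1-u^2)X^{6\lfloor\ell/6\rfloor+6}}{1-X^6}+u\gamma_{\ell+1}X^{\ell+1}.\tag{2.3}$$
In rank two,
$$H_p(l_1,l_2)=\sum_{i=0}^{l_2+1}\sum_{i'\ge0}G_i(l_2,i)G_{i+i'}(l_1,i')X_1^{i+i'}X_2^iP_{l_2+i'-i}(X_2).\tag{2.4}$$

The *$i$-index* of $X^{\mathbf k}$ is $l_i+k_{i-1}+k_{i+1}-2k_i$. A series is *$i$-decomposable* if it is a combination of terms $X^{\mathbf k}P_\ell(X_i)$ in which $\ell\ge0$ is the $i$-index of $X^{\mathbf k}$. We call these $X^{\mathbf k}$ the *base monomials*.

### 2.5. Quoted results

For a class function $\Psi$ put
$$Z(\mathbf v;\mathbf m,\Psi)=\sum_{\mathbf C}H(\mathbf C;\mathbf m)\Psi(\mathbf C)\prod_i|C_i|^{-v_i},$$
summed modulo sixth powers of units. Its *residue* is the value of $\prod_i(v_i-\frac16)Z$ at $v_1=\dots=v_r=\frac16$. We use the following results, stated in our normalisation.

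**(F1)** [CGP, Pu; see also BBF, CO]. Put $T_iX^{\mathbf k}=X^{\mathbf k}(P_\ell(X_i)-1)$, with $\ell$ the $i$-index. The $T_i$ satisfy the braid relations, and $H_p(\mathbf l)=\sum_{w\in S_{r+1}}T_w1$. This is also the local factor used in [CG].

In particular $H_p$ is symmetric under reversal of $1,\dots,r$. Fixing rows $0,\dots,i-1$ of a pattern and summing over the rest gives a monomial times an $H_p$ in $X_i,\dots,X_r$, whose parameters are the indices of that monomial. These two facts show that $H_p$ is $i$-decomposable for every $i$.

**(F2)** [To]. Give weight $1$ to entries with $a_{ij}=a_{i-1,j}$, weight $u$ to those with $a_{ij}=a_{i-1,j-1}$, and weight $1+u$ to the others. The sum over patterns is then $s_{\mathbf l}(X)\prod_{\alpha>0}(1+uX^\alpha)$, where $s_{\mathbf l}$ is the irreducible character normalised to have constant term $1$. Hence this polynomial dominates $H_p(\mathbf l)$ coefficientwise.

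**(F3)** [CG, §6]. The series $Z$ converges absolutely when all $\operatorname{Re}v_i$ are large, and continues meromorphically. Put $\mathcal G(v)=\zeta_F(1+6v)\prod_{j=1}^5\Gamma(v+\frac j6)^{[F:\mathbb Q]/2}$, up to an exponential factor, and $Z^*=Z\prod_{\alpha>0}\mathcal G(\alpha(\mathbf v))$. Then $Z^*$ has at most simple poles, along $\alpha(\mathbf v)=\pm\frac16$, and
$$Z^*(\mathbf v;\mathbf m,\Psi)=|m_i|^{-v_i}\sum_{\Psi'}A_{\Psi,\Psi'}(v_i)Z^*(\sigma_i\mathbf v;\mathbf m,\Psi').$$
Here $\sigma_i$ sends $v_i\mapsto-v_i$ and $v_{i\pm1}\mapsto v_{i\pm1}+v_i$. The $A_{\Psi,\Psi'}$ are quotients of exponential polynomials, depending only on the class of $\mathbf m$. The convexity argument giving the continuation also gives polynomial growth in $\mathbf m$ and in vertical strips, away from poles.

**(F4)** [KP, Chapter II; Ca, Theorem 1.1]. In rank one, $Z(v;m,\Psi)$ and $Z(v;mp^6,\Psi)$ have the same residue. The theta representation of the six-fold cover of $GL(5)$ is globally generic. Hence, for $S$ large and $r=4$, some $Z(\mathbf v;\mathbf 1,\Psi)$ has non-zero residue.

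**(F5)** [BBFH; KP, §§I.2, II.1]. For Borel Eisenstein series on the six-fold cover of $SL_3(F_S)$, the big cell exponential sums in the $\mathbf m$-th Whittaker coefficient are $\doteq|C_1C_2|H(\mathbf C;\mathbf m)$. In the constant term, the primes outside $S$ contribute $\prod_{\alpha>0,\,w\alpha<0}\zeta^S(6\alpha(\mathbf v))/\zeta^S(1+6\alpha(\mathbf v))$ to the cell of $w$.

**(F6)** [GL; BGL, Theorem 1.3]. For $6\nmid t$,
$$\sum^*_{|a|\le M}\Big|\sum^*_{|b|\le N}\theta_b(a/b)^t\Big|^2\lessapprox\big(M+N+(MN)^{2/3}\big)\sum|\theta_b|^2.$$
For $t=3$ the term $(MN)^{2/3}$ may be omitted.

## 3. The Möbius function as a residue

In this section we prove Theorem 1.3. We evaluate a residue exactly, and then express it as a short sum.

Replacing the local factor of $Z$ at $p$ by a monomial gives, up to an exponential factor, a series of the same kind for $S\cup\{p\}$. So finitely many local factors may be replaced by Laurent polynomials. Fix all the data except the factor $h$ at $p$, and let $R(h)$ be the residue.

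**Lemma 3.1 (Hecke relations).** *One has $R(X^{\mathbf k}X_i^6)=u^2R(X^{\mathbf k})$. If the $i$-index of $X^{\mathbf k}$ is congruent modulo $6$ to $\ell\in\{0,\dots,5\}$, then*
$$\gamma_{\ell+1}R(X^{\mathbf k}X_i^{\ell+1})=uR(X^{\mathbf k}).\tag{3.1}$$
*In particular $R(X^{\mathbf k})=0$ if $\ell=5$. Moreover $R(H_p(v_p(\mathbf m)))=c_pR(1)$, where $c_p>0$ is independent of $\mathbf m$.*

*Proof.* The first claim is the substitution $C_i\mapsto p^6C_i$.

For the second, take $\operatorname{Re}v_j$ large for $j\ne i$ and fix those $C_j$. Use the local factor $X^{\mathbf k}(P_{\ell+6}-P_\ell)(X_i)$ at $p$. By decomposability and (2.2), the sum over $C_i$ is a finite combination of differences $Z(v_i;mp^6,\Psi')-Z(v_i;m,\Psi')$. By (F4) these have no pole at $v_i=\frac16$, so the residue vanishes. Now
$$P_{\ell+6}-P_\ell=(1-u^2)X^6+u\gamma_{\ell+1}X^{\ell+1}(X^6-1),$$
which gives (3.1). For $\ell=5$ it reads $-u^3R=uR$.

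Inserting these relations in (2.3) gives $R(X^{\mathbf k}P_\ell)=(1+u^2)R(X^{\mathbf k})$ whenever $\ell\in\mathbb Z$ is the index. Thus $R\circ T_i=u^2R$, and (F1) gives the last claim with $c_p=\sum_wq^{-\operatorname{length}(w)}$. ∎

Put $\mathcal Z(\mathbf v)=|n|^{\varpi\cdot\mathbf v}Z(\mathbf v;(1,n,1,1),\Psi)$.

**Proposition 3.2 (Evaluation of the residue).** *There is a choice of $\Psi$, depending only on the class of $n$, for which $\mathcal Z$ has residue $\tau(n)$.*

*Proof.* At each $p\mid n$, Lemma 3.1 lets us replace the local factor by the constant $c_p$. The symbols in $H(\mathbf C;1,n,1,1)$ are those attached to the form
$$Q=\sum_{i=1}^4k_i^2-k_1k_2-k_2k_3-k_3k_4-k_0k_2,\tag{3.2}$$
where $k_0$ is the valuation of $n$. Put $\kappa=(3,6,4,2)$ and substitute $C_i'=C_in^{\kappa_i}$. The form becomes $Q(0,\mathbf k')-6k_0k_2'+21k_0^2$. Hence the residue of $\mathcal Z$ is
$$|n|^3\prod_{p^l\|n}c_p\,\chi_p(n)^{3l}$$
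times the residue of a series with $\mathbf m=\mathbf 1$ and with local factor $X^{l\kappa}$ at $p^l\|n$. Its class function is the image of $\Psi$ under a bijection depending only on the class of $n$.

Attach to $X^{\mathbf k}$ the vector $(4,3,2,1,0)-\sum k_i(e_i-e_{i+1})\in\mathbb Z^5$. Its consecutive differences are the indices plus one. By Lemma 3.1, $R$ vanishes if two adjacent entries are congruent modulo $6$, and otherwise swapping them multiplies $R$ by a non-zero constant. If their difference is $\delta\in\{1,\dots,5\}$, the constant is $u/\gamma_\delta$.

For $\mathbf k=l\kappa$ the vector is congruent, after translation, to $(4+l,3+l,2,1,0)$. So $R(X^{l\kappa})=0$ unless $l\equiv0,1\pmod6$. For $l=1$ the vector is $(1,0,4,3,2)$, which is reached by six swaps with differences $1,2,2,3,3,4$. Therefore
$$R(X^\kappa)=\frac{q^{-3}}{\gamma_1\gamma_2}R(1),\qquad R(X^{(l+6)\kappa})=q^{-15}R(X^{l\kappa}).$$
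We now use Lemma 3.1 again to replace $c_p$ by $H_p(\mathbf 0)$.

The product $\prod_{p^l\|n}\gamma_3^l\chi_p(n)^{3l}$ is a class function, by the product formula for Weil indices [W2]. After dividing by it, the factor at $p\|n$ is $\gamma_3/(\gamma_1\gamma_2)=-\bar\eta(p)$, and increasing $l$ by $6$ multiplies the factor by $q^3$. These are the coefficients in (1.1). So the residue is $\doteq\tau(n)$ times the residue of some $Z(\mathbf v;\mathbf 1,\Psi')$, and $\Psi'$ is at our disposal. The claim follows from (F4). ∎

*Proof of Theorem 1.3.* Regard $\mathbf v$ as the vector with $(\mathbf v,\alpha_i)=v_i$. For $J\subset\{1,\dots,4\}$, let $\rho_J$ be half the sum of the positive roots of $J$. Let $\mathcal Z_J$ be the residue of $\mathcal Z$ along $v_j=\frac16$, $j\in J$.

Let $J'=J\cup\{i\}$. Let $e$ be the vector in the span of $J'$ which is orthogonal to $J$ and has $(e,\alpha_i)=1$. Then $\rho_{J'}/6=\rho_J/6+y_0e$ with $y_0>0$. Take $\mathbf v'$ orthogonal to $J'$, with its remaining coordinates of very large real part, and consider the line $\mathbf v'+\rho_J/6+ye$. Let $\mathcal G_J(y)$ be the product of the $\mathcal G(\alpha(\mathbf v))$ over the positive roots of $J'$ which are not roots of $J$. On this line $\mathcal G_J\mathcal Z_J$ has finitely many poles coming from roots of $J'$. Its residue at $y_0$ is $\mathcal G_J(y_0)\mathcal Z_{J'}$, and $\mathcal G_J(y_0)\ne0,\infty$.

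The product of the long elements of $J'$ and $J$ sends $J$ to a subset $J^*\subset J'$. It sends the line to $\mathbf v'+\rho_{J^*}/6-ye^*$, and $J^*$ has the same $y_0$. By (F3), $\mathcal G_J(y)\mathcal Z_J$ is a combination of terms $A(y)\mathcal G_{J^*}(-y)\mathcal Z_{J^*}$, with $A$ a quotient of exponential polynomials. No power of $|n|$ appears, because of the factor $|n|^{\varpi\cdot\mathbf v}$.

Choose an entire function $h$, of gaussian decay in vertical strips, with $h(y_0)\mathcal G_J(y_0)=1$, whose zeroes cancel:

- the other poles of $\mathcal G_J\mathcal Z_J$ just mentioned;
- the poles of $\mathcal G_J(y)$ in $\operatorname{Re}y>-y_0$;
- the poles of each $A(y)\mathcal G_{J^*}(-y)$ in $\operatorname{Re}y<y_0$.

One can take $e^{y^2}$ times a polynomial times the denominators of the $A$, with any zero at $y_0$ divided out.

Apply the residue theorem to $h\mathcal G_J\mathcal Z_J$ between two distant vertical lines, and use the functional equation on the left line. This writes $\mathcal Z_{J'}$ as a finite sum of integrals of $\mathcal Z_J$ and $\mathcal Z_{J^*}$ over a line far to the right. The kernels are holomorphic and rapidly decaying in $\operatorname{Re}y>-y_0$.

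After four such steps, $\tau(n)$ is a finite sum of integrals
$$\int\mathcal Z\Big(\sum_{j=1}^4y_je_j\Big)\prod_jh_j(y_j)\,dy_j$$
inside the region of absolute convergence. The $e_j$ are orthogonal, each is a non-negative combination of simple roots, and $\sum_jy_{0,j}e_j=\rho/6$. Expanding $\mathcal Z$ gives the formula in the theorem.

If all $v_i>-\frac16$, then $\mathbf v=\sum\sigma_je_j$ with $\sigma_j>-y_{0,j}$. Moving the contours in the weight to $\operatorname{Re}y_j=\sigma_j$ gives the bound $O(e^{-\mathbf v\cdot\mathbf t})$. ∎

## 4. Applying Poisson summation

Let $\beta$ be a primitive lattice vector with $Q(\beta)=0$, and put $x=X^\beta$. On a line $\mathbf k+\mathbb Z\beta$ the number $t=B(\beta,\mathbf k)$ is constant. Call $f_p$ *smooth along $\beta$* if on each such line it is a Laurent polynomial, possibly divided by $1-ux$ when $6\mid t$. Let $\Gamma_\beta$ act on that line as multiplication by
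$$\gamma_tx\quad(6\nmid t),\qquad\frac{1-ux}{1-u/x}\quad(6\mid t),$$
the result being expanded in powers of $1/x$. Then $\Gamma_\beta f_p$ is smooth along $-\beta$, and $\Gamma_{-\beta}=\Gamma_\beta^{-1}$. Directly from the definitions,
$$\Gamma_\beta:\ \sum_\ell(ux)^\ell G_{-t}(\ell,i)\longmapsto\begin{cases}(ux)^i&i\ge1,\\(1-u/x)^{-1}&i=0,\ 6\mid t.\end{cases}\tag{4.1}$$

**Lemma 4.1 (One summation).** *Suppose that each $f_p$ is smooth along $\beta$, and equals $(1-ux)^{-1}$ on $\mathbb Z\beta$ for almost all $p$. Let $V$ oscillate in the direction $\beta$. Then*
$$\Sigma(f,V)=\sum_i\theta_i\,\Sigma(\Gamma_\beta f,V_i).$$
*The $V_i$ are cutoffs with the same rotation character as $V$. Their sizes are those of $V$ multiplied by $T_i^\beta$, where $\sum_i|\theta_i|T_i^\sigma\ll1$ for each fixed $\sigma<\frac12$. The $\theta_i$ and $V_i$ do not depend on $f$.*

*Proof.* Take $\beta$ as first basis vector and fix $c_2,\dots,c_r$. The summand is $\prod_v\Phi_v(c_1)$, where $\Phi_S=|c_1|^{-1/2}V$ and $\Phi_p(c_1)=u^{-v_p(c_1)}f_p(v_p(\mathbf c))\chi_p(c_1)^t$. The hypotheses make this an adelic Schwartz–Bruhat function.

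Apply Poisson summation. The zero frequency vanishes because $V$ oscillates. Write the other frequencies as $1/c_1'$. The Fourier transform of $\chi_p^t1_{v_p=k}$ is $q^{-k}u\gamma_t\chi_p^{-t}1_{v_p=-k-1}$ for $6\nmid t$, and that of $1_{v_p\ge k}$ is $q^{-k}1_{v_p\ge-k}$. This produces $\Gamma_\beta f_p$, with the weight $|c_1'|^{-1/2}\hat\Phi_S(1/c_1')$.

If $V$ is located at $c_1\approx x_1$ and $T=c_1'/x_1$, this weight and its logarithmic derivatives are $O_A\big(\prod_{v\in S}|T|_v^{-1/2}(1+|T|_v^{-1})^{-A}\big)$. A radial partition of unity finishes the proof. ∎

Thus a bound for $\Sigma(\Gamma_\beta f,\cdot)$ by a sum of monomials in the sizes also holds for $\Sigma(f,\cdot)$, provided each monomial has exponent less than $\frac12$ in the direction $\beta$.

We will twice need the sums
$$\mathsf S_{s,t}(i,j,k)=\sum\chi_p(a)^s\chi_p(b)^t,$$
over units $a\bmod p^i$ and $b\bmod p^j$ with $ap^j+bp^i\equiv p^k\pmod{p^{i+j}}$. Here $6\mid s$ if $i=0$, and $6\mid t$ if $j=0$. The sum vanishes unless the two smallest of $i,j,k$ have a common value $e$. It equals $1$ if $e=0$. If $e\ge1$, solving the congruence gives, with $\varphi$ Euler's function,
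$$\mathsf S_{s,t}(i,j,k)=\begin{cases}\varphi(p^e)1_{6\mid s+t}&k>e,\\ \varphi(p^e)1_{6\mid s}&j>e,\\ \varphi(p^e)1_{6\mid t}&i>e,\\ q^{e-1}J(\chi_p^s,\chi_p^t)&i=j=k.\end{cases}\tag{4.2}$$

Now let $Q(\beta)=Q(\beta')=0$ and $B(\beta,\beta')=-1$, and put $x=X^\beta$, $x'=X^{\beta'}$. Suppose $B(\beta,\mathbf k)=B(\beta',\mathbf k)=-t$, and let $r\ge0$, with $6\mid t$ if $r=0$. We call
$$A=X^{\mathbf k}\sum_{\ell\ge0}(ux)^\ell G_t(\ell,r)P_\ell(x'/x)$$
a *string*.

**Lemma 4.2 (Two summations).** *$A$ is smooth along $\beta$, $\Gamma_\beta A$ is smooth along $\beta'$, and*
$$\Gamma_{\beta'}\Gamma_\beta A=X^{\mathbf k}(xx')^r\sum_{\ell\ge0}(u/x')^\ell G_{-t-r}(\ell,r)P_\ell(x'/x).$$

*Proof.* Multiplying out two Gauss sums gives
$$G_t(\ell,r)G_j(\ell,j)=\sum_{k\le r+j}q^{-k}\mathsf S_{t,j}(r,j,k)G_{t+j}(\ell,r+j-k).$$
So $A$ is smooth, and by (4.1)
$$\Gamma_\beta A=X^{\mathbf k}\sum_{j,k\ge0}u^{r+j+k}\mathsf S_{t,j}(r,j,k)\,x^{r-k}x'^j.\tag{4.3}$$
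The right side of the lemma is a string for the pair $(-\beta',-\beta)$. Applying $\Gamma_{-\beta'}$ to it therefore gives (4.3) with $\mathsf S_{-t-r,k}(r,k,j)$ in place of $\mathsf S_{t,j}(r,j,k)$. These agree in each case of (4.2). In the last case one uses $J(\chi_p^t,\chi_p^e)=J(\chi_p^{-t-e},\chi_p^e)$. ∎

For $\mathbf k=0$ and $r=0$, (4.3) equals $(1-ux')^{-1}$ on $\mathbb Z\beta'$, as Lemma 4.1 requires.

The sum in Theorem 1.4 is $\Sigma(f,V)$ for the form (3.2), with
$$f_p=\sum_{k\ge0}(uX_0)^kH_p(0,k,0,0).$$
Here the $i$-index of $X^{\mathbf k}$ is $-B(\alpha_i,\mathbf k)$. Put
$$\beta_3=\alpha_0,\qquad\beta_2=\alpha_0+\alpha_2,\qquad\beta_1=\alpha_0+\alpha_1+\alpha_2,$$
$$y_i=X^{-\beta_i},\qquad z_1=X_3/(y_1y_2),\qquad z_2=z_1X_4.$$
Then $Q(\beta_i)=0$, and $B(\beta_i,\beta_j)=-1$ for $i\neq j$. The monomial $y^\lambda z^\mu$ has indices $\lambda_1-\lambda_2$, $\lambda_2-\lambda_3$ and $\mu_1-\mu_2$ at $1$, $2$ and $4$.

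**Proposition 4.3 (Three summations).** *Each step in $\tilde f=\Gamma_{\beta_1}\Gamma_{\beta_2}\Gamma_{\beta_3}f$ meets the conditions on local factors in Lemma 4.1, and*
$$\tilde f_p=\sum_{\lambda,\mu}K(\lambda,\mu)\,y^\lambda z^\mu\,H_p(\lambda_1-\lambda_2,\lambda_2-\lambda_3)(X_1,X_2)\,P_{\mu_1-\mu_2}(X_4),\tag{4.4}$$
*summed over partitions with at most three and two parts respectively. Put*
$$E(\lambda,\mu)=|K(\lambda,\mu)|\,q^{\frac{|\lambda|-3\lambda_3}2+\frac{\mu_1-\mu_2}4}\Big(q^{-\frac{|\lambda|}2}+q^{\frac13-\frac{|\lambda|}6-\frac{|\mu|}3}\Big).$$
*The non-zero terms are of three types.*

- *Type 0: $K((\ell,0,0),(s,0))=u^\ell G_{-2s}(\ell,s)$ for $\ell,s\ge0$.*
- *Type I: $\lambda=(s,1,0)$ and $\mu=(s,1)$ with $s\ge1$. Here $|K|=u^{s+1}$, so $E\ll q^{-2/3-(s-1)/4}$.*
- *Type II: $\lambda_3\ge1$. These satisfy $\sum E(\lambda,\mu)q^{-3\varepsilon|\mu|}\ll q^{-1}$.*

*Proof. Step 1: the first summation.* Let $h_r(k)$ be the coefficient of $X_2^r$ in $H_p(0,k,0,0)$. The top row is $(k+4,k+3,2,1,0)$, and the entries $a_{ij}$ with $j\ge2$ are at most $r+2$.

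If $k\ge r$, the constraints $a_{12}\le a_{01}$ and $a_{22}\le a_{11}$ are strict, so $h_r(k)$ does not depend on $k$. Consider, in row $1$ or row $2$, the leftmost entry with $j\ge2$ and $a_{ij}>a_{i-1,j}$. It is less than $a_{i-1,j-1}$, by the preceding remark if $j=2$ and by strictness of the row if $j>2$. So a non-zero weight forces $6\mid s_{12}$ and $6\mid s_{22}$, and hence $6\mid r=s_{12}+s_{22}$.

It follows that $h_r$ is a combination of the $G_r(\cdot,i)$ with $i\le r$, where $i=0$ occurs only if $6\mid r$. So $f_p$ is smooth along $\beta_3$. By (4.1), only non-negative powers of $y_3$ occur in $\Gamma_{\beta_3}f_p$, and the part free of $y_3$ comes from $i=r$.

For $r\ge1$, the coefficient of $G_r(\cdot,r)$ is $(h_r(r-1)-h_r(r))/\delta_r$, where $\delta_r=G_r(r-1,r)-G_r(r,r)$. Only patterns whose row $2$ is $(r+2,1,0)$ affect this difference. Writing $a_{12}=2+i$ and $a_{11}=k+3+e$, they contribute $H_p(r,0)(X_3,X_4)$ times
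$$\sum_{i=0}^r\sum_{e=0}^1X_1^{i+e}\,G_i(k,i)\,(u\gamma_{i+1})^e\,G_{r-i}(k+e-i,r-i).$$
Note that $\delta_r$ depends only on $r\bmod6$, and equals $-1$ if $6\mid r$. Taking the difference between $k=r-1$ and $k=r$, the terms with $e=0$ give $\delta_r\sum_{i\le r}G_i(r,i)X_1^i$. The terms with $e=1$ give $\delta_ru\gamma_{r+1}X_1^{r+1}$. The total is $\delta_rP_r(X_1)$. Including the immediate case $r=0$, the part of $\Gamma_{\beta_3}f_p$ free of $y_3$ is
$$\sum_{r\ge0}(u/y_2)^rP_r(X_1)\,H_p(r,0)(X_3,X_4).\tag{4.5}$$

*Step 2: the other two summations.* Consider a series on a plane $\mathbf k+\mathbb Z\beta+\mathbb Z\beta'$, where $\beta'-\beta=\alpha_i$. Suppose that it is smooth along $\beta$ and $i$-decomposable, with base monomials on finitely many $\beta$-lines. Then it is a finite combination of strings: match the lowest line by strings, subtract, and repeat.

Use patterns in the reversed order, and fix rows $0,1,2$. This writes the coefficient of $X_3^{k_3}X_4^{k_4}$ in $H_p(0,k,0,0)$ as a combination of terms $X_1^{j_1}X_2^{j_2}H_p(l_1,l_2)$ with $j_1,j_2,l_1\le k_3$. By (2.4) and its mirror image:

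- in the $2$-decomposition, the base exponent of $X_2$ is at most $k_1+k_3$;
- in the $1$-decomposition, the base exponent of $X_1$ is at most $2k_3+1$.

Also, $\Gamma_\beta$ preserves $i$-decomposability whenever $B(\beta,\alpha_i)=0$.

So Lemma 4.2 applies to $f_p$ with the pair $(\beta_3,\beta_2)$, and then to $\Gamma_{\beta_3}f_p$ with the pair $(\beta_2,\beta_1)$. In both cases the plane through the origin carries the string with $r=0$. This proves the first assertion, and shows that $\tilde f_p$ is decomposable at $1$, $2$ and $4$.

*Step 3: the expansion.* Fix $|\lambda|$ and $|\mu|$, and take a monomial of $\tilde f_p$ with $(\lambda_3,\lambda_2,\mu_2)$ lexicographically least. One exists because $\lambda_3\ge0$ and each value of $\lambda_3$ carries finitely many terms. It is a base monomial for all three decompositions, so $\lambda$ and $\mu$ are partitions. Subtract the corresponding term of (4.4) and repeat. This terminates, and proves (4.4).

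By (2.4),
$$H_p(r,0)=\sum_{s\ge0}G_s(r,s)X_3^sP_s(X_4)+u\gamma_1\sum_{s\ge1}G_{s+1}(r,s)X_3^{s+1}X_4P_{s-1}(X_4).$$
Hence Lemma 4.2 transforms (4.5) into
$$\sum_\ell(uy_1)^\ell P_\ell(X_1)\Big[\sum_{s\ge0}G_{-2s}(\ell,s)z_1^sP_s(X_4)+u\gamma_1y_1y_2\sum_{s\ge1}G_{-2s-1}(\ell,s)z_1^sz_2P_{s-1}(X_4)\Big].$$
Since $2s+1$ is odd, the last Gauss sum forces $\ell=s-1$. These are the terms of types 0 and I.

*Step 4: type II.* Give $X_0,\dots,X_4$ positive values, and use the resulting weighted $\ell^1$ norm. We use two choices:

| $\log_q(X_0,\dots,X_4)$ | $\log_q y$ | $\log_q z$ |
|---|---|---|
| $(0,0,0,\frac14,-\frac12)$ | $(0,0,0)$ | $(\frac14,-\frac14)$ |
| $(-\frac14,0,-\frac1{12},\frac7{12},-\frac12)$ | $(\frac13,\frac13,\frac14)$ | $(-\frac1{12},-\frac7{12})$ |

In both, $uX_0$ times any of the ten monomials of $s_{(0,1,0,0)}$ is at most $q^{-1/4}$. Also $uX^\alpha\le1$ for every positive root, except that $uX_3=q^{1/12}$ in the second. By (F2), $\|f_p\|\ll1$ and $\|f_p\|\ll q^{1/12}$ respectively.

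Now multiply $X_1$ and $X_2$ by $q^{-\varepsilon}$. This decreases $\|f_p\|$, and multiplies $y^\lambda z^\mu$ by at least $q^{-3\varepsilon|\mu|}$. Since $q^{-2/5}\le X^{\beta_i}\le1$, each $\Gamma_{\beta_i}$ is bounded. Since $X_1,X_2,X_4\le q^{-\varepsilon}$ and $q$ is large, each product $H_pP$ in (4.4) is within $\frac12$ of $1$ in norm. Hence $\sum|K|y^\lambda z^\mu\ll\|f_p\|$.

In terms of the tabulated values, the first part of $E$ is $|K|y^\lambda z^\mu q^{-3\lambda_3/2}$ for the first choice. The second part is $|K|y^\lambda z^\mu q^{1/3-17\lambda_3/12}$ for the second choice. As $\frac1{12}+\frac13-\frac{17}{12}=-1$, the claim follows. ∎

## 5. Large sieve estimates

**Lemma 5.1 (Quadratic twists).** *Let $\xi$ be a sextic character modulo $r$, let $j\in\mathfrak o$ be non-zero, and let $V$ be a cutoff of sizes $L,\Delta$ which oscillates in the first variable. Put $\alpha(h)=\xi(h)\sum_dg_1(jh,d)V(h,d)$. Then*
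$$\sum_h|\alpha(h)|^2\lessapprox L+L^{1/2}\Delta,\tag{5.1}$$
$$\sum^*_{|y|\le U}\Big|\sum_h(h/y)^3\alpha(h)\Big|^2\lessapprox(U+L)(L+L^{1/2}\Delta)+U|r|^{1/2}L^{1/2}\Delta.\tag{5.2}$$

*Proof.* Separate variables. First suppose that the sum over $d$ has the form $\sum^*_d\theta_d\overline{(h/d)}$, with $\theta_d\ll\Delta^{-1/2}$. Write $h=h_0s^2$ with $h_0$ squarefree. Localise smoothly to $|s|\asymp Y$, put $L_0=L/Y^2$, and separate variables again.

The constant in (F6) for the sizes $L_0,\Delta$ is $\ll L_0+L_0^{1/2}\Delta$. Summing this over $s$ gives (5.1).

For (5.2), ignore for the moment the condition $(s,y)=1$. The sum over $s$ is then
$$T(d)=\sum_s\overline{(s/d)}^{\,2}\xi(s)^2V_1(s),$$
where $V_1$ oscillates. By Mellin inversion, $T(d)$ is $Y^{1/2}$ times a rapidly convergent average of entire Hecke $L$-functions on the critical line, of conductor $O(\Delta|r|)$. Their approximate functional equations have length $\lessapprox(\Delta|r|)^{1/2}$. Apply (F6) with $t=2$ to the squarefree part, prime to $r$ and $S$, of the summation variable, and Minkowski's inequality to the remaining part. Together with the trivial bound, this gives
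$$\Delta^{-1}\sum\nolimits^*_d|T(d)|^2\lessapprox Y\min(Y,|r|^{1/2}).$$
Now apply (F6) with $t=3$ to $(y,h_0)$, and with $t=-1$ to $(h_0,d)$. We obtain
$$(U+L_0)(L_0+L_0^{1/2}\Delta)\,Y\min(Y,|r|^{1/2}),$$
which is within (5.2). The condition $(s,y)=1$ is restored by Möbius inversion. A common divisor $e$ replaces $U,L$ by $U/|e|,L/|e|^2$, and the sum over $e$ converges.

In general write $d=d_0d_1$, with $d_0$ squarefree, $d_1$ powerful and $(d_0,d_1)=1$. For fixed $d_1$, the sum over $d_0$ has the form above. As a function of $h$, $g_1(jh,d_1)$ is a sum of $\lessapprox1$ terms $\theta\,1_{h_1\mid h}\,\xi_1(h/h_1)$. Here $\xi_1$ is a sextic character modulo some $r_1\mid d_1$, $|\theta|\le|r_1|^{-1/2}$, and $h_1r_1$ agrees with $d_1$ at the primes not dividing $j$.

Apply the case already proved, with sizes $L/|h_1|$ and $\Delta/|d_1|$ and with modulus dividing $rr_1$. Each right side shrinks by at least the norm of the part $d_1'$ of $d_1$ prime to $j$. Since $\sum_{d_1}|d_1'|^{-1/2}\lessapprox1$, Minkowski's inequality completes the proof. ∎

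**Lemma 5.2 (Cubic twists).** *Given $b\neq0$ and $\mathbf t=(t_p)_{p\mid b}$, let $b_*$ be the product of the $p\mid b$ with $6\nmid t_p+v_p(b)$. Let $V$ be a cutoff of sizes $N,\ o\sqrt N$, oscillating in the first variable and radial in the second. Then*
$$\sum^*_{\substack{|y|\le U\\(y,b)=1}}\Big|\sum_{m,d}\frac{g_{\mathbf t}(m,b)\,(m/y)^4\,g_1(m,d)}{|m|^{1/2}}V(m,d)\Big|^2\lessapprox(1+o)\Big(\frac U{|b|^{1/2}}+\frac{U^2|bb_*|^{1/2}}N\Big).$$

*Proof.* We may restrict $y$ to one class and one box, with $|y|\asymp U$. Up to a factor of modulus one depending on $y$, we have $(m/y)^4=|y|^{1/2}g_2(m,y)$.

The local factors of the inner sum are therefore strings, with $x=X_m$ and $x'=X_mX_d$. Their parameters $(t,r)$ are $(t_p,v_p(b))$ for $p\mid b$, $(2,1)$ for $p\mid y$, and $(0,0)$ otherwise. (The twists $t$ are recorded by an extra coordinate, which is held fixed.)

Apply Lemma 4.1 twice, and then Lemma 4.2. The parameter $t$ becomes $-t-r$, which is $-3$ for $p\mid y$. In the variables given by $m=(yb)^2/h$ and $d=d'yb/h$, the sum becomes
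$$\sum_{h,d'}|h|^{-1/2}g_{\mathbf t'}(h,b)\,(h/y)^3\,g_1(h,d'),\qquad t'_p=-t_p-v_p(b),$$
against cutoffs. The square root of the claimed bound has exponent at most $\frac14$ in both directions of summation. So it suffices to prove that bound for this sum, with $h$ of size $N'=U^2|b|^2/N$ and $d'$ of size $o\sqrt{N'}$. We separate $y$ from the cutoff.

The function $g_{\mathbf t'}(h,b)$ is a sum of terms $\theta\,1_{j\mid h}\,\xi(h/j)$, one for each squarefree $r$ with $b_*\mid r\mid b$. Here $j=b/r$, $\xi$ is a sextic character modulo $r$, and $|\theta|^2\le|b_*|/|r|^2$. By (5.2), such a term contributes
$$\lessapprox\frac{|b_*|}{|r|^2|j|}\Big(U|r|^{1/2}+\frac{N'}{|j|}\Big)(1+o)|j|^{1/2}.$$
Since $|b_*|\le|r|$, this is acceptable. ∎

## 6. Proof of Theorem 1.4

We estimate the two factors described in the introduction separately, and then combine them.

### 6.1. Estimation of the $GL(3)$ factor

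For $o_1,o_2>0$ put
$$\mathcal L=\max\big(1,\ o_1^2/o_2,\ o_2^2/o_1,\ o_1^3,\ o_2^3,\ o_1^2o_2^2\big)^{1/12}.$$
Let $\mathcal W(m_1,m_2)$ be the supremum of $|\sum_{\mathbf C}H(\mathbf C;\mathbf m)V(\mathbf C)|$ over a bounded family of cutoffs of sizes $o_1|m_1^2m_2|^{1/3}$ and $o_2|m_1m_2^2|^{1/3}$.

**Proposition 6.1 (Mean square of $\mathcal W$).** *One has $\sum_{|m_i|\asymp M_i}\mathcal W(\mathbf m)^2\lessapprox M_1M_2^2\mathcal L^2$.*

*Proof.* Sixth powers of units do not change $H$, so the cutoffs can be moved into a common box which is bounded at the finite places. By Fourier expansion it suffices to treat a single $V$.

Let $\mathsf N$ and $\mathsf T$ be the upper unipotent and diagonal subgroups of $SL_3(F_S)$. Choose an archimedean $t_0\in\mathsf T$, and generators $m_i$, so that the $m_it_0^{\alpha_i}$ lie in a fixed compact subset of $F_S^\times$. On the six-fold cover define a genuine function, supported on the big cell, by
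$$\phi(n'tw_0n)=|t|^\rho V'(t)\phi_0(n).$$
Here $\phi_0$ is a fixed bump function of small support on $\mathsf N$, and $V'$ is $V$ translated by $w_0t_0w_0^{-1}$ and multiplied by a class function. Put
$$\mathsf E(g)=\sum_{\gamma\in\mathsf N(\mathfrak o)\backslash SL_3(\mathfrak o)}\phi(\gamma g).$$
Unfolding and using (F5), the Whittaker coefficients of $\mathsf E$ satisfy
$$|\mathsf E^{\mathbf m}(t_0)|\asymp(M_1M_2)^{-1}\Big|\sum_{\mathbf C}H(\mathbf C;\mathbf m)V(\mathbf C)\Big|.\tag{6.1}$$
On the support of $\phi$ we have $|t|^{\mathbf v}\asymp\mathbf o^{-\mathbf v}$, where $\mathbf o^{\mathbf v}=o_1^{v_1}o_2^{v_2}$.

We first bound the norm of $\mathsf E$. Take $\mathbf v=(1+\varepsilon)\rho/6$, and let $\mathsf f_{\mathbf v}(ntk)=|t|^{\rho+\mathbf v}$. The sum of $|\phi|$ over left translates by $\mathsf T(\mathfrak o)$ is $\ll\mathbf o^{\mathbf v}\mathsf f_{\mathbf v}$. At this $\mathbf v$, both the zeta quotients in (F5) and the intertwining integrals at $S$ converge absolutely. So the constant term of $\mathsf E$ is $\ll\mathbf o^{\mathbf v}\sum_w\mathsf f_{w\mathbf v}$. Pairing it with $\phi$ gives
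$$\|\mathsf E\|_2^2\ll\sum_w\mathbf o^{\mathbf v-w\mathbf v}\lessapprox\mathcal L^2.$$
The same bound holds for derivatives of $\mathsf E$ on the right.

A unit ball about a point $ntk$ of a Siegel set maps to the quotient with multiplicity $O(|t|^{2\rho})$. Sobolev's inequality therefore gives
$$|\mathsf E(g)|^2\lessapprox\mathcal L^2\mathcal E(g),\tag{6.2}$$
and likewise for derivatives. Here $\mathcal E$ is the convergent, non-metaplectic Borel Eisenstein series formed from $\mathsf f_{(1+\varepsilon)\rho}$.

Let $\mathsf U$ be the unipotent group of the last column. Write $t_0=t_1z$, with $t_1$ in the upper left $SL_2$ and $z$ commuting with that group. The non-zero frequencies of $\mathsf U$ are $(0,m_2)\gamma$ with $\gamma\in\mathsf N_2(\mathfrak o)\backslash SL_2(\mathfrak o)$. So Parseval's identity and (6.2) give
$$\sum_{m_2}\sum_\gamma|\mathsf E_{(0,m_2)}(\gamma hz)|^2\lessapprox\mathcal L^2\int_{\mathsf U(\mathfrak o)\backslash\mathsf U}\mathcal E(nhz)\,dn.$$
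Integrate over the $h\in SL_2(\mathfrak o)\backslash SL_2(F_S)$ of height $O(M_1)$.

On the right, use a Siegel set with height $Y=|t^{\alpha_1}|$, where $1\ll Y\ll M_1$, and measure $dY/Y^2$. Here $Y_2=|t^{\alpha_2}|\asymp(YM_1M_2^2)^{-1/2}\ll1/Y$. Up to $\mathcal P^{O(\varepsilon)}$, the six terms in the constant term of $\mathcal E$ are
$$1,\quad Y,\quad Y_2,\quad Y^2Y_2,\quad YY_2^2,\quad Y^2Y_2^2.$$
Each is $O(Y)$, so the integral is $\lessapprox\mathcal L^2$.

On the left, the unfolded region contains a fixed-width neighbourhood of the closed horocycle through $t_1$. This has volume $\asymp M_1$. Bessel's inequality along the horocycle, and Sobolev's inequality in the neighbourhood, give $M_1\sum_{\mathbf m}|\mathsf E^{\mathbf m}(t_0)|^2\lessapprox\mathcal L^2$. Now use (6.1). ∎

### 6.2. Estimation of the cubic factor

**Proposition 6.2 (Mean square of $\mathcal B$).** *Let $\xi$ be a sextic character modulo $r$, and let $j$ be composed of primes dividing $r$. Let $V$ be a cutoff of sizes $N,\ o\sqrt{|j|N}$, oscillating in the first variable and radial in the second. Put $\alpha(c)=\xi(c)\sum_dg_1(jc,d)V(c,d)$. Then*
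$$\sum_{|a|\le M}\Big|\sum_cg_{-2}(a,c)\alpha(c)\Big|^2\lessapprox(1+o)|j|^{1/2}\big(M+M^{1/3}(N|r|)^{2/3}\big).$$

*Proof.* We may assume that $\alpha$ is supported in one class. Put $\mathcal B(a;m)=\sum_cg_{-2}(a,c)\alpha(mc)$. Let $k$ be $1$ or a prime not dividing $r$, and put $N_k=N/|k|^3$. We first prove
$$\sum_{|al^2|\le M}|\mathcal B(a;k^3l)|^2\lessapprox(1+o)|j|^{1/2}|k|^2M\qquad(M\gg N_k|r|).\tag{6.3}$$
The extra sum over $l$ is what makes the dual expression a sum of squares.

*Step 1: Poisson summation in $a$.* Majorise the range by $w(al^2)$. Here $w\ge0$ is a radial Schwartz function on $F_S$ of mass $\asymp M$, with Fourier transform supported in a box of volume $\asymp1/M$. Expand the square and sum over $a\in\mathfrak o$. Using (2.1), we obtain
$$\sum_{c,c'}\frac{\alpha(k^3c)\overline{\alpha(k^3c')}}{|cc'|}\sum_{y\in\mathfrak o}\hat w\Big(\frac y{cc'}\Big)\prod_p\chi_p(y)^{2i'-2i}\,\mathcal K_p,$$
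where $i,i',\kappa$ are the valuations of $c,c',y$ at $p$, and
$$\mathcal K_p=\sum_{\ell\le i,i'}\mathsf S_{2\ell-2i,\,2i'-2\ell}(i-\ell,i'-\ell,\kappa)=q^i1_{i=i'<\kappa}+\varphi(p^\kappa)1_{3\mid\kappa}1_{i,i'\ge\kappa}.$$
The last equality follows from (4.2), since $J(\chi,\bar\chi)$ is $q-2$ for trivial $\chi$ and $-1$ otherwise.

The term $y=0$ is $\ll M\sum_c|\alpha(k^3c)|^2/|c|$, which is acceptable by (5.1). For $y\ne0$, the kernel is a positive combination of rank one kernels, indexed by certain divisors $e$ of $y$, with weights at most $|e|$. At each prime, one of two conditions is imposed on $c$:

- a *shell* condition, $v_p(c)=v_p(e)<\kappa$;
- a *tail* condition, $v_p(c)\ge v_p(e)=\kappa$, where $3\mid\kappa$.

At $p\mid r$, the character $\xi$ forces $v_p(c)=v_p(e)=0$, which we count as a shell. After separating variables and using (2.1), these terms contribute
$$\lessapprox\frac M{N_k^2}\sum_{|y|\ll N_k^2/M}\ \sum_e|e|\,\Big|\sum\nolimits'_c\alpha(k^3c)\prod_p\chi_p(c)^{-2v_p(y)}\Big|^2.$$
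Here the prime indicates the conditions above, and $V$ has been replaced by another cutoff of the same kind.

*Step 2: the dual sum.* Write $y=y_0y_1$, where $y_0$ is the product of the primes $p\nmid kr$ dividing $y$ exactly once. Use the variable $m=jk^3c$. The primes of $y_0$ supply the character $(m/y_0)^4$. At the other primes we use
$$1_{\ell\ge i}=\sum_{i'\le i}q^{i'-i}G_0(\ell,i'),\qquad1_{\ell=i}=\frac{G_t(\ell,i+1)}{u\gamma_t}\quad(6\nmid t).$$
An untwisted shell is a difference of two tails.

Lemma 5.2 now applies to the sum over $y_0$. The prime $p$ contributes factors $A_p,B_p$ to its two terms as follows, up to constants:

| condition | $A_p$ | $B_p$ |
|---|---|---|
| $v_p(m)\ge i$ | $q^{-i/2}$ | $q^{(i+1)/2}$ |
| $v_p(m)=i$ | $q^{(1-i)/2}$ | $q^{i/2+2}$ |
| $v_p(m)=1$, twist $\chi_p^{-4}$ | $1$ | $q^2$ |

The last row improves on the second because $t_p+v_p(b)=4+2$, so that $p\nmid b_*$. The total is
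$$\lessapprox(1+o)\sum_{y_1,e}\Big(N_k\frac{|jk^3e|}{|y_1|}\prod A_p+\frac{N_k^2}M\frac{|e|}{|y_1|^2}\prod B_p\Big).$$
The local contributions to these two sums are bounded as follows.

- For $p\mid r$, they are at most $q^{v_p(j)/2+1/2}$ and $q^{v_p(j)/2+2}$.
- For $p=k$, they are at most $q^{3/2}$ and $q^2$.
- For any other $p\mid y_1$ we have $\kappa\ge2$, and they are at most $q^{-\kappa/2}$ and $q^{(1-\kappa)/2}$. When $\kappa=2$, the latter improves to $q^{-2}$ if $p\nmid e$, and to $q^{-1}$ if $p\mid e$, by the last row.

In the third case both local sums are $O(1/q)$. So the total is
$$\lessapprox(1+o)|j|^{1/2}|k|^2\big(N_k|r|^{1/2}+N_k^2|r|^2/M\big).$$
This proves (6.3), and with it the proposition for $M\ge N|r|$.

*Step 3: amplification by cubes.* Let $M<N|r|$. Let $k\nmid ar$ be a prime with $k\in F_S^{\times6}$, and put $F_\ell(z)=\sum_iG_{-2i}(\ell,i)z^i$ at this prime. Then
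$$F_0=1+u\gamma_{-2}z,\qquad F_1=1+u\gamma_2z^2,\qquad F_3=1+(1-u^2)z^3+u\gamma_{-2}z^4,$$
so that $(1+z^3)F_0=F_3+u\gamma_{-2}zF_1$. For $k\nmid c$, reciprocity gives
$$g_{-2}(ak^\ell,ck^i)=G_{-2i}(\ell,i)\,\chi_k(ac)^{2i}\chi_k(c)^{2\ell}\,g_{-2}(a,c).$$
Combining these,
$$\mathcal B(a;1)=\mathcal B(ak^3;1)+u\gamma_{-2}\chi_k(a)^2\mathcal B(ak;k)-\mathcal B(a;k^3).$$

Let $Y$ be a large constant times $\mathcal P^\varepsilon(N|r|/M)^{1/3}$. By the prime ideal theorem for ray classes, each $a$ admits $\gg Y/\log Y$ such primes with $|k|\asymp Y$. Average over them.

The first two terms on the right occur, with multiplicity $\lessapprox1$, in the case $k=1$ of (6.3) with range $O(MY^3)$. They therefore contribute $\lessapprox Y^{-1}(1+o)|j|^{1/2}MY^3$. The third contributes $\lessapprox(1+o)|j|^{1/2}Y^2M$, by (6.3) itself. Finally $MY^2\lessapprox M^{1/3}(N|r|)^{2/3}$. ∎

### 6.3. Combining the estimates

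Use the basis $y_1,X_1,X_2,z_1,X_4$. The corresponding variables are
$$a=C_3^2/n,\qquad b_1=C_1C_3/n,\qquad b_2=C_2/n,\qquad c=C_3,\qquad d=C_4,$$
and (3.2) becomes
$$(k_{b_1}^2+k_{b_2}^2-k_{b_1}k_{b_2}-k_ak_{b_1})+(2k_ak_c-2k_c^2)+(k_d^2-k_ck_d).$$
Our cutoffs oscillate in $c$ and are radial in $d$. Write the sizes of the five variables as $M,\ o_1M^{2/3},\ o_2M^{1/3},\ N,\ oN^{1/2}$. We claim that, for all sizes,
$$\Sigma(\tilde f,V)\lessapprox\big(M^{1/2}+M^{1/6}N^{1/3}\big)\,\mathcal L\,(1+o)^{1/2}.\tag{6.4}$$

Expand the product of the local factors (4.4). Let $\sigma$ record a squarefree $r$ together with a pair $(\lambda,\mu)$ of type I or II at each $p\mid r$. At all other primes take the sum of the type 0 terms. Define products over $p\mid r$:
$$K_\sigma=\prod K(\lambda,\mu),\qquad a_\sigma=\prod p^{|\lambda|},\qquad c_\sigma=\prod p^{|\mu|},$$
$$m_1=\prod p^{\lambda_1-\lambda_2},\qquad m_2=\prod p^{\lambda_2-\lambda_3},\qquad j=\prod p^{\mu_1-\mu_2}.$$
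Divide out the base monomials and use (2.2). The contribution of $\sigma$ is $K_\sigma$ times
$$\sum_a\frac{\xi'(a)}{|a|^{1/2}}\sum_{\mathbf b}H(\mathbf b;m_1a,m_2)\sum_{c,d}\xi(c)\,g_{-2}(a,c)\,g_1(jc,d)\,V_\sigma,$$
where $\xi,\xi'$ are sextic characters modulo $r$. The cutoff $V_\sigma$ has sizes $M/|a_\sigma|$ in $a$ and $N/|c_\sigma|$ in $c$. Its other sizes are those of Propositions 6.1 and 6.2, with the same $o_1,o_2,o$.

Separate variables, and apply Cauchy–Schwarz in $a$ and Proposition 6.2. Since $|m_1m_2^2|=\prod q^{|\lambda|-3\lambda_3}$, the contribution of $\sigma$ is
$$\lessapprox\big(M^{1/2}+M^{1/6}N^{1/3}\big)(1+o)^{1/2}\,\Omega_\sigma\prod_{p\mid r}E(\lambda,\mu),\qquad\Omega_\sigma^2=\sum_{\substack{|a|\asymp M/|a_\sigma|\\(a,r)=1}}\frac{\mathcal W(m_1a,m_2)^2}{|m_1am_2^2|}.$$

Fix the type II part of $\sigma$. The pair $(m_1a,m_2)$ then determines the type I part. So Proposition 6.1 gives $\sum\Omega_\sigma^2\lessapprox\mathcal L^2$, summed over type I parts. The squares of the type I values of $E$ sum to $O(q^{-4/3})$ at each prime. By Cauchy–Schwarz, the sum over type I parts is $\lessapprox\mathcal L$.

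The sum over type II parts is $\lessapprox1$ by Proposition 4.3, because $|r|\ll M$ and $|c_\sigma|\ll N$. This proves (6.4).

In each direction $\beta_i$, the size $M$ has exponent $-1$, the quantities $N$ and $o$ are constant, and $\mathcal L$ has exponent at most $\frac16$. Also $V$ oscillates in these directions. So three applications of Lemma 4.1 give (6.4) for $\Sigma(f,V)$ as well.

For the sizes in Theorem 1.4,
$$M=D^{3/5}e^{2t_3},\quad N=D^{4/5}e^{t_3},\quad o_1=e^{t_1-t_3/3},\quad o_2=e^{t_2-2t_3/3},\quad o=e^{t_4-t_3/2}.$$
In (6.4) the exponent of $D$ is at most $\frac1{10}+\frac4{15}=\frac{11}{30}$. The coefficients of $t_1,t_2$ lie in $[-\frac1{12},\frac14]$, that of $t_3$ lies in $[\frac14,1]$, and that of $t_4$ lies in $[0,\frac12]$. Theorem 1.4 follows. ∎

## 7. A new zero-free half-plane

We now prove Theorem 1.1.

### 7.1. Selection of the field and the twist

Let $\omega$ be a unitary Hecke character of a number field $F_0$, and let $F$ be obtained by adjoining the twelfth roots of unity. The $L$-function of $\omega\circ N_{F/F_0}$ is a product of unitary Hecke $L$-functions of $F_0$, one of which is $L(s,\omega)$. None of the factors has a pole in $\operatorname{Re}s<1$, and non-vanishing in $\operatorname{Re}s\ge1$ is classical. So we may assume that $\omega$ is a character of $F$.

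Since $\eta^2$ is non-trivial on the rotations at our fixed complex place, so is one of $\omega\eta$ and $\bar\omega\eta$. By complex conjugation we may assume that $\nu=\omega\eta$ is non-trivial there. Fix $\varepsilon$, and enlarge $S$ to contain the conductors of $\omega$ and $\eta$. Then $n\mapsto\nu(n\mathfrak o)$ is the restriction of a character of $F_S^\times$, and it oscillates.

### 7.2. Conclusion of the proof

Let $V_0\in C_c^\infty(0,\infty)$, and insert Theorem 1.3 into the sum
$$\sum_n\tau(n)\nu(n)|n|^{-1/2}V_0(|n|/D)$$
over ideals. Radial partitions of unity express it as a combination of the sums in Theorem 1.4. There are boundedly many for each $\mathbf t\in\mathbb Z^4$, with coefficients $O\big(\min_{\mathbf v\in[-1/8,\,2]^4}e^{-\mathbf v\cdot\mathbf t}\big)$. The sum is therefore
$$\ll D^{11/30+O(\varepsilon)}\sum_{\mathbf t}e^{-(\frac1{24}-O(\varepsilon))\|\mathbf t\|_1}\ll D^{11/30+O(\varepsilon)},$$
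uniformly for $V_0$ in bounded sets.

A smooth dyadic decomposition now continues the series
$$\sum_n\frac{\tau(n)\nu(n)}{|n|^s}=\frac{L^S(6s-3,\nu^6)}{L^S(s,\omega)}$$
holomorphically to $\operatorname{Re}s>\frac{13}{15}+O(\varepsilon)$. The numerator is an absolutely convergent, non-zero Euler product for $\operatorname{Re}s>\frac23$. So $L^S(s,\omega)$ has no zero in the half-plane of continuation. The omitted Euler factors are finite and non-zero there, so the same holds for $L(s,\omega)$. Letting $\varepsilon\to0$ proves Theorem 1.1. ∎

## 8. Further remarks

Corollary 1.2 gives $\Lambda\le\frac{121}{450}$ without computation. By itself this does not improve the computer-assisted bounds for $\Lambda$. It does show that the region $y^2>\frac{121}{225}-2t$, for $0\le t<\frac{121}{450}$, never needs checking in the barrier criterion of [Po].

The exponent $\frac{13}{15}$ is determined by the term $M^{1/3}(N|r|)^{2/3}$ in Proposition 6.2. If that term could be dropped, the same argument would give $\Theta\le\frac45$. We do not know how to do this.

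## References

[BBF] B. Brubaker, D. Bump, S. Friedberg, *Weyl group multiple Dirichlet series, Eisenstein series and crystal bases*, Ann. of Math. 173 (2011).

[BBFH] B. Brubaker, D. Bump, S. Friedberg, J. Hoffstein, *Weyl group multiple Dirichlet series III*, Ann. of Math. 166 (2007).

[BGL] V. Blomer, L. Goldmakher, B. Louvel, *L-functions with n-th order twists*, IMRN (2014).

[Ca] Y. Cai, *Fourier coefficients for theta representations on covers of general linear groups*, Trans. Amer. Math. Soc. 371 (2019).

[CG] G. Chinta, P. Gunnells, *Constructing Weyl group multiple Dirichlet series*, J. Amer. Math. Soc. 23 (2010).

[CGP] G. Chinta, P. Gunnells, A. Puskás, *Metaplectic Demazure operators and Whittaker functions*, Indiana Univ. Math. J. 66 (2017).

[CO] G. Chinta, O. Offen, *A metaplectic Casselman–Shalika formula for $GL_r$*, Amer. J. Math. 135 (2013).

[dB] N. G. de Bruijn, *The roots of trigonometric integrals*, Duke Math. J. 17 (1950).

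[EP] C. Eckhardt, S. J. Patterson, *On the Fourier coefficients of biquadratic theta series*, Proc. London Math. Soc. 64 (1992).

[GL] L. Goldmakher, B. Louvel, *A quadratic large sieve inequality over number fields*, Math. Proc. Cambridge Philos. Soc. 154 (2013).

[HB] D. R. Heath-Brown, *A mean value estimate for real character sums*, Acta Arith. 72 (1995).

[He] I. Heckenberger, *The Weyl groupoid of a Nichols algebra of diagonal type*, Invent. Math. 164 (2006).

[KP] D. Kazhdan, S. J. Patterson, *Metaplectic forms*, Publ. Math. IHÉS 59 (1984).

[L1] B. Liu, *Improved zero-free half-planes for the quasi-Riemann hypothesis*, arXiv:2610.12234.

[L2] B. Liu, *Zero-free half-planes for Hecke L-functions over number fields and Quasi-Riemann Hypothesis*, arXiv:2610.26835.

[L3] B. Liu, *On a complete written proof of the Generalized Riemann Hypothesis for Dirichlet L-Functions*, arXiv:2611.38136.

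[O1] OpenAI, *The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane Re s > 7/8*, github.com/openai/math (2026).

[O2] OpenAI, *The Quasi-Riemann Hypothesis* (the 11/12 proof), github.com/openai/math (2026).

[Po] D. H. J. Polymath, *Effective approximation of heat flow evolution of the Riemann ξ function, and a new upper bound for the de Bruijn–Newman constant*, Res. Math. Sci. 6 (2019).

[PR] M. Planat, D. J. Raymond, *Certified collision exclusion and an unconditional upper bound Λ < 0.156821 for the de Bruijn–Newman constant*, arXiv:2611.06245.

[PT] D. Platt, T. Trudgian, *The Riemann hypothesis is true up to $3\cdot10^{12}$*, Bull. London Math. Soc. 53 (2021).

[Pu] A. Puskás, *Whittaker functions on metaplectic covers of GL(r)*, arXiv:1605.05400.

[RT] B. Rodgers, T. Tao, *The de Bruijn–Newman constant is non-negative*, Forum Math. Pi 8 (2020).

[SW] W. Sawin, I. Whitehead, *Functional equations of axiomatic multiple Dirichlet series, Weyl groupoids, and quantum algebra*, preprint (2025).

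[To] T. Tokuyama, *A generating function of strict Gelfand patterns and some formulas on characters of general linear groups*, J. Math. Soc. Japan 40 (1988).

[W1] A. Weil, *Jacobi sums as "Grössencharaktere"*, Trans. Amer. Math. Soc. 73 (1952).

[W2] A. Weil, *Sur certains groupes d'opérateurs unitaires*, Acta Math. 111 (1964).

[XS] Y. Xu, H. Sang, *Amplified moments and a refinement of the quasi-Riemann hypothesis*, arXiv:2610.15291.
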